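\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\LL}{{\mathbb L}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\Sym}{\operatorname{Sym}}
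\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Zero-cycles and the Lefschetz standard conjecture]
{Bloch's conjecture on zero-cycles and the standard conjecture of
Lefschetz type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The simplest case of the generalized Bloch conjecture says that a smooth
projective complex variety without holomorphic forms has trivial Chow
group of zero-cycles. We show that this statement forces the inverse of
every hard Lefschetz isomorphism to be the image of a K{\"u}nneth
projector under an algebraic correspondence. The same then holds for every
motivated class, and in particular for every Hodge class on an abelian
variety. The proof goes through the motives of normal crossing varieties.

As an application, we show that Bloch's conjecture over $\C$, with no
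further hypothesis, implies Grothendieck's standard conjecture of Lefschetz
type for all members of any bounded family of smooth projective varieties
over finite fields of large characteristic.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}
The aim of this paper is to find out how much Bloch's conjecture on
zero-cycles says about algebraic cycles of arbitrary dimension. Mumford and
Roitman showed that a nonzero holomorphic form of positive degree on a
smooth projective complex variety produces zero-cycles of degree zero which
are not rationally trivial. Bloch \cite{Bloch} conjectured the converse for
surfaces. The simplest extension of his conjecture to higher dimension is
the following.

\begin{conj}[$GBC_0$]\label{conj:GBC}
Let $X$ be a smooth connected projective variety over $\C$ such that
$H^0(X, \Omega^i_X) = 0$ for all $i > 0$. Then $CH_0(X)_{\Q} \cong \Q$.
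\end{conj}

This is the case of trivial Albanese variety in the generalized Bloch
conjecture as formulated by Krishna \cite[Conjecture~1.1]{Krishna}. It is
therefore also contained in his conjectures for singular varieties, and in
the recent variant of Burke \cite{Burke}. A proof for surfaces has been
announced in \cite{OpenAI}. In every higher dimension it is open.

On the other side stand Grothendieck's standard conjectures
\cite{Kleiman}. Let $X$ be smooth, connected and projective of dimension
$d$. The conjecture of K{\"u}nneth type asks that the K{\"u}nneth
components $\pi^i_X \in H^{2d-i}(X) \otimes H^i(X)$ of the diagonal be
algebraic. Over finite fields this is a theorem of Katz and Messing
\cite{KM}. The conjecture of Lefschetz type is open both over $\C$ and over
finite fields ({\sl cf.} \cite{Milne}). It reads as follows.

\begin{conj}[$B(X)$]\label{conj:B}
Let $\eta \in H^2(X)$ be an ample class. For every $i \le d$, the inverse
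of the isomorphism $\eta^{d-i} : H^i(X) \to H^{2d-i}(X)$ is induced by an
algebraic correspondence.
\end{conj}

Conjectures on the vanishing of zero-cycles and conjectures on the
existence of cycles are usually assumed side by side. For instance, the
results of \cite{Krishna} on normal threefolds assume both Bloch's
conjecture and a case of the general Hodge conjecture. Voisin
\cite{VoisinCI} uses a consequence of Conjecture~\ref{conj:B} to pass from
the Hodge conjecture to Bloch's for general complete intersections. In the
opposite direction, Beilinson \cite{Beilinson} deduced the standard
conjectures in characteristic zero from the existence of the motivic
$t$-structure. Voisin \cite[Theorem~2.7]{VoisinHK} expressed
Conjecture~\ref{conj:B} in degree two in terms of a filtration on $CH_0$.
It is also a familiar idea that once the K{\"u}nneth projectors are
algebraic, one can reach Conjecture~\ref{conj:B} by applying to them a
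version of Bloch's conjecture for arbitrary correspondences ({\sl cf.}
\cite{Jannsen2}, \cite[Chapter~11]{VoisinBook}).
Conjecture~\ref{conj:GBC} is too weak for this argument. It mentions no
correspondences, and on the face of it, it says nothing about a variety
which carries a holomorphic form.

In the present work, we show that it nevertheless has strong consequences
for all smooth projective varieties. Our main result is
Theorem~\ref{thm:main}:

\smallskip
{\sl If $GBC_0$ holds, then for every smooth projective complex variety
$X$, the inverse of each hard Lefschetz isomorphism has the form
$\Gamma_*(\pi^j_T)$, where $T$ is smooth projective and $\Gamma$ is an
algebraic correspondence from $T \times T$ to $X \times X$.}
\smallskip

The K{\"u}nneth conjecture is not assumed here. For this reason the result
can be reduced modulo primes and combined with the theorem of Katz and
Messing. We obtain in Theorem~\ref{thm:finite}:

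\smallskip
{\sl If $GBC_0$ holds, then $B(X)$ holds for all smooth connected
$X \subset \P^n_{\ov{\mathbb F}_p}$ with a given Hilbert polynomial, as
soon as $p$ is large in terms of $n$ and this polynomial. In particular, it
holds for almost all reductions of any smooth projective variety over a
number field.}
\smallskip

Over $\C$, the main result shows that under $GBC_0$ every motivated class
in the sense of Andr{\'e} \cite{Andre} has the form $\Gamma_*(\pi^j_T)$.
This covers all Hodge classes on abelian varieties and all classes which
occur in the variational Hodge conjecture (Corollary~\ref{cor:motivated}).

The proof is arranged as follows. Section~\ref{section:prelims} collects
what we need about motives. In Section~\ref{section:double}, we construct
varieties without holomorphic forms out of the powers of a double cover of
a rational variety. Applied to them, $GBC_0$ says that a certain exterior
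power of the motive of the double cover is divisible by the Lefschetz
motive $\LL$. Relations of this shape were predicted by Voisin
\cite{VoisinSelf}. They are analogues of the finite-dimensionality of
Kimura \cite{Kimura} and O'Sullivan for the birational motives of Kahn and
Sujatha \cite{KS}.

In Section~\ref{section:SNC}, we degenerate twice and carry this relation
to a normal crossing variety, one of whose components dominates any given
variety. The use of nearby cycles to spread finiteness properties of
motives is due to Ayoub \cite{AyoubCons}, and specialization modulo $\LL$
is also at the heart of \cite{NS}. What matters for us is that the exponent
in the relation stays sharp.

In Section~\ref{section:Kunneth}, we adjoin the K{\"u}nneth projectors to
the algebraic classes and obtain a semisimple category by the method of
Jannsen \cite{Jannsen} (compare \cite{AK2}). In
Section~\ref{section:forms}, we draw two conclusions from the sharp
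relation in this category. A simple motive with a holomorphic form is
self-dual. A motive of Hodge coniveau $c$ becomes divisible by $\LL^c$
after tensoring with a motive which has a holomorphic form. A comparison of
determinants removes this auxiliary factor in Section~\ref{section:main}
and proves the main result. The applications are given in
Section~\ref{section:appl}.

We close with a word on the limits of these results. They are implications
between conjectures, and we prove no new case of $GBC_0$. We have not been
able to deduce the K{\"u}nneth conjecture over $\C$ from $GBC_0$, and so we
do not obtain $B(X)$ in characteristic zero from $GBC_0$ alone. The bound
on the characteristic in Theorem~\ref{thm:finite} is not effective.

\section{Preliminaries on motives and nearby cycles}\label{section:prelims}
Chow groups, motives and singular cohomology are taken with rational
coefficients. Varieties are defined over $\C$ unless another field is
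mentioned. A tensor functor is a $\Q$-linear symmetric monoidal functor. In
a $\Q$-linear idempotent complete tensor category, $\Lambda^m M$ and
$\Sym^m M$ denote the images of the antisymmetrizer and the symmetrizer on
$M^{\otimes m}$. They are preserved by tensor functors, and
\begin{equation}\label{eqn:sum}
\Lambda^m(M \oplus N) \cong
\bigoplus_{a+b=m} \Lambda^a M \otimes \Lambda^b N .
\end{equation}
Graded vector spaces and complexes carry the Koszul sign rule.

\subsection{Motives modulo $\LL$}
For a field $k$ of characteristic zero, let $DM(k)$ be Voevodsky's
triangulated category of geometric motives \cite{Voevodsky}. For a
projective $k$-scheme $X$, we write $h(X)$ for the dual of its Voevodsky
motive, so that $h$ is contravariant. The category of Chow motives is a
full tensor subcategory of $DM(k)$, and $h(\P^1) = \one \oplus \LL$. If $X$
is nonempty, the unit $\one \to h(X)$ is split, and we denote its cokernel
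by $\wt{h}(X)$.

Let $X' \to X$ be a morphism of projective schemes which is an isomorphism
outside a closed subscheme $Z \subset X$, and let $Z'$ be the inverse image
of $Z$. Descent for the $cdh$ topology gives an exact triangle
\begin{equation}\label{eqn:cdh}
h(X) \to h(X') \oplus h(Z) \to h(Z') \to h(X)[1].
\end{equation}
The same holds for $\wt{h}$ if $Z'$ is nonempty. This includes the
Mayer-Vietoris triangle of a cover by two closed subschemes.

Let $\sE \subset DM(k)$ be the thick subcategory generated by the $h(X)$
with $X$ smooth projective. Let $\sI \subset \sE$ be the thick subcategory
generated by the $h(X) \otimes \LL$. It is a tensor ideal of $\sE$. We
write $M \equiv N$ if $M, N \in \sE$ become isomorphic in the Verdier
quotient $\sE/\sI$. Thus $M \equiv 0$ means that $M \in \sI$. Since the
quotient functor is a tensor functor, $M \equiv N$ implies
$\Lambda^m(M[d]) \equiv \Lambda^m(N[d])$.

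\begin{lem}\label{lem:chain}
In \eqref{eqn:cdh}, suppose that $Z$ is smooth and that $Z'_{\rm red}$ is a
chain of projective line bundles over $Z$, consecutive members meeting
along a section. Then the cone of $h(X) \to h(X')$ lies in $\sI$.
\end{lem}
\begin{proof}
By \eqref{eqn:cdh}, it is also the cone of $h(Z) \to h(Z')$. By
Mayer-Vietoris and the projective bundle formula, the latter is a
successive extension of copies of $h(Z) \otimes \LL$.
\end{proof}

We let a correspondence on $X \times X$ act on zero-cycles from the first
factor to the second, and on $h(X)$ in the opposite direction.

\begin{lem}[Bloch-Srinivas]\label{lem:BS}
Let $X$ be a smooth connected projective complex variety and let $e$ be an
idempotent correspondence which acts as zero on $CH_0(X)$. Then the summand
of $h(X)$ cut out by $e$ lies in $\sI$. In particular, $\wt{h}(X) \equiv 0$
if $X$ is rational.
\end{lem}
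\begin{proof}
By \cite{BS} (see also \cite[\S 10.2]{VoisinBook}), $e$ is supported on
$D \times X$ for a divisor $D$. If $\wt{D}$ is a resolution of $D$, then
$e$ factors through the Gysin map $h(\wt{D}) \otimes \LL \to h(X)$. For the
last assertion, take $e = \Delta_X - X \times \{x\}$.
\end{proof}

\subsection{Nearby cycles}
Let $S$ be a smooth complex curve with function field $K$. Fix a closed
point $s \in S$ and a local parameter at $s$. For a projective morphism
$f : \sX \to S$, Ayoub has constructed a nearby cycle functor $\Psi_f$ from
motives over the generic fiber $X_K$ to motives over the special fiber
$X_s$. It comes with a unit map $\one \to \Psi_f \one$. We write $\Psi$
when $f$ is the identity. We call $f$ {\sl semistable} if $\sX$ is smooth
along $X_s$ and $X_s$ is a reduced strict normal crossing divisor.

\begin{thm}[{\cite[\S\S 3.3, 3.5]{Ayoub}}]\label{thm:Ayoub}
The following hold.
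\begin{enumerate}
\item $\Psi : DM(K) \to DM(\C)$ is a triangulated tensor functor, and
$\Psi(\LL) \cong \LL$.
\item There is an isomorphism $\Psi(h(X_K)) \cong f_{s*}\Psi_f \one$,
compatible with the units.
\item Suppose that $f$ is semistable. Let $D$ be a component of $X_s$ and
let $v : D^{\circ} \to D$ be the complement of the other components. Then
the restriction of $\one \to \Psi_f \one$ to $D$ is the adjunction map
$\one_D \to v_* \one_{D^{\circ}}$.
\end{enumerate}
\end{thm}

The main points are Th{\'e}or{\`e}mes~3.5.17 and 3.3.44 of {\sl loc. cit.}
Part (2) gives a specialization map $h(X_s) \to \Psi(h(X_K))$ which
respects the units.

\begin{cor}\label{cor:sp}
If $f$ is semistable, the cone of $h(X_s) \to \Psi(h(X_K))$ lies in $\sI$.
In particular, $\Psi(h(X_K)) \in \sE$ and
$\wt{h}(X_s) \equiv \Psi(\wt{h}(X_K))$.
\end{cor}
\begin{proof}
The cone is $f_{s*}\sC$, where $\sC$ is the cone of
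$\one \to \Psi_f\one$. For a nonempty set $I$ of components of $X_s$, let
$D_I$ be their intersection, which is smooth and projective. By
Mayer-Vietoris, it suffices to show that the direct image of each
$\sC|_{D_I}$ lies in $\sI$. Choose $D \in I$. By
Theorem~\ref{thm:Ayoub}(3) and purity, $\sC|_D$ is a successive extension
of shifts of the objects $\one_{D_{I'}} \otimes \LL^{|I'|-1}$, where
$D \in I'$ and $|I'| \ge 2$. Hence the direct image of $\sC|_{D_I}$ is a
successive extension of shifts of the objects
$h(D_{I \cup I'}) \otimes \LL^{|I'|-1} \in \sI$. Finally, $h(X_s) \in \sE$
by Mayer-Vietoris.
\end{proof}

\subsection{Weight complexes}
We pass from mixed motives to pure ones by the following result. The
functor is due to Bondarko \cite{Bondarko} and its compatibility with
tensor products is proven in \cite{Aoki}.

\begin{thm}\label{thm:weight}
There is a triangulated tensor functor from $DM(\C)$ to the homotopy
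category of bounded complexes of Chow motives, which sends a Chow motive to
itself placed in degree zero.
\end{thm}

\section{Zero-cycles on powers of double covers}\label{section:double}
This section contains our only direct use of $GBC_0$. Let $V$ be a smooth
projective rational variety of dimension $n \ge 2$ and let $\sA$ be a very
ample line bundle on $V$. We put
\[
r = r(V, \sA) = \dim H^0(V, \omega_V \otimes \sA).
\]
By Kodaira vanishing and Serre duality, $H^i(V, \sA^{-1})$ is zero for
$i < n$ and has dimension $r$ for $i = n$.

\begin{prop}\label{prop:double}
Assume $GBC_0$. Let $T \to V$ be the double cover defined by a section of
$\sA^{2}$ with smooth zero locus. Then
$\Lambda^{r+1}(\wt{h}(T)[n]) \equiv 0$.
\end{prop}
\begin{proof}
The covering involution gives a decomposition $h(T) = h(V) \oplus h^-$, and
$\wt{h}(T) \equiv h^-$ by Lemma~\ref{lem:BS}. The direct image of $\sO_T$
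is $\sO_V \oplus \sA^{-1}$. By Hodge symmetry, the space of all holomorphic
forms on $T$ is therefore $\C \oplus F$, where $F = H^{n,0}(T)$ has
dimension $r$ and the involution acts on $F$ by $-1$.

Put $m = r+1$. The group $G = \{\pm 1\}^m \rtimes \mathfrak{S}_m$ acts on
$T^m$. Consider its nontrivial character
\[
\epsilon(a_1, \dots, a_m; \sigma) =
a_1 \cdots a_m \cdot {\rm sgn}(\sigma)^{n+1},
\]
and let $e$ be the corresponding idempotent of $\Q[G]$. The summand $M$ of
$h(T^m)$ cut out by $e$ is the part of $(h^-)^{\otimes m}$ on which
$\mathfrak{S}_m$ acts by ${\rm sgn}^{n+1}$. Shifting each factor by $n$
twists this action by ${\rm sgn}^n$. Hence
$\Lambda^m(h^-[n]) \cong M[mn]$, and we have to show that $M \equiv 0$.

Let $G_0$ be the kernel of $\epsilon$. The holomorphic forms on $T^m$ are
given by $(\C \oplus F)^{\otimes m}$. A form fixed by $G_0$ is the sum of a
form fixed by $G$ and a form in the $\epsilon$-eigenspace. The forms fixed
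by $G$ are the constants. The $\epsilon$-eigenspace lies in
$F^{\otimes m}$, where $\sigma$ acts by ${\rm sgn}(\sigma)^n$ times the
usual permutation of the factors. So this eigenspace consists of the
alternating tensors, and it vanishes because $m > \dim F$.

Let $Z$ be a resolution of singularities of $T^m/G_0$. Pull-back along the
dominant rational map $T^m \dashrightarrow Z$ embeds the holomorphic forms
on $Z$ into the $G_0$-invariant holomorphic forms on $T^m$. Hence $Z$ has
no holomorphic forms of positive degree, and $GBC_0$ gives
$CH_0(Z) \cong \Q$. This group surjects onto
$CH_0(T^m/G_0) \cong CH_0(T^m)^{G_0}$. The degree map is thus injective on
$CH_0(T^m)^{G_0}$. Since $e \cdot CH_0(T^m)$ consists of $G_0$-invariant
cycles of degree zero, it vanishes. We conclude by Lemma~\ref{lem:BS}.
\end{proof}

\begin{remk}\label{remk:double}
The variety $T^m/G_0$ is a double cover of the symmetric power
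$V^m/\mathfrak{S}_m$, which is rational by \cite{Mattuck}. So all results
of this paper need $GBC_0$ only for the smooth projective models of affine
hypersurfaces of the form $z^2 = f(x_1, \dots, x_N)$.
\end{remk}

\section{Motives of some normal crossing varieties}\label{section:SNC}
We now specialize the relation of Proposition~\ref{prop:double}. In this
section $K = \C(t)$. As $\ov{K}$ is abstractly isomorphic to $\C$, an
algebraic statement proven for all complex varieties also holds over
$\ov{K}$.

\begin{lem}\label{lem:pencil}
Let $W$ be a smooth quasi-projective variety. Let $D_1, D_2, D_3$ be smooth
divisors on $W$ whose sum has strict normal crossings, with $D_3$ linearly
equivalent to $D_1 + D_2$. Let $s_1, s_2, s_3$ be their equations, and
suppose that
\[
\sX = \{s_1 s_2 = t s_3\} \subset W \times \A^1
\]
is projective over $\A^1$. Then $X_K$ is smooth, and for all $m$ and $d$,
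\[
\Lambda^m(\wt{h}(X_{\ov{K}})[d]) \equiv 0 \ \Longrightarrow \
\Lambda^m(\wt{h}(D_1 \cup D_2)[d]) \equiv 0 .
\]
\end{lem}
\begin{proof}
Put $X_0 = D_1 \cup D_2$ and $Z = D_1 \cap D_2 \cap D_3$. Let $\sX'$ be the
blow-up of $\sX$ along $D_1 \times \{0\}$. The ideal $(s_1, t)$ is
invertible on $\sX$ outside $Z \times \{0\}$, and the family is already
semistable at the points of $X_0 \setminus Z$. Near $Z$, the $s_i$ are part
of a system of local coordinates on $W$. The two charts of $\sX'$ are
\[
s_1 = ta, \ \ s_3 = a s_2 \qquad {\rm and} \qquad
t = s_1 b, \ \ s_2 = b s_3 .
\]
So $\sX'$ is semistable at $t = 0$, and in particular $X_K$ is smooth. Its
special fiber $X'_0$ is the union of the blow-up of $D_1$ along $Z$ and of
$D_2$. Lemma~\ref{lem:chain} gives $\wt{h}(X_0) \equiv \wt{h}(X'_0)$.

The category $DM(\ov{K})$ is the colimit of the categories $DM(K')$ over
the finite extensions $K'$ of $K$ ({\sl cf.} \cite[\S 4.3]{CD}). By the
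hypothesis, there are therefore such a field $K' = \C(S)$ and a smooth
projective $K'$-scheme $Y$ such that $\Lambda^m(\wt{h}(X_{K'})[d])$ lies in
the thick subcategory generated by $h(Y) \otimes \LL$. By the semistable
reduction theorem \cite{KKMS}, we can enlarge $K'$ so that $Y$ has a
projective semistable model at a point $s \in S$ above $0$.

The pull-back of $\sX'$ to $S$ has the local equation $xy = u^e$ along the
double locus of $X'_0$, where $u$ is a parameter at $s$ and $e$ is the
ramification index. Blowing up the singular locus repeatedly gives a
projective semistable model of $X_{K'}$. Its special fiber $X''_0$ is
obtained from $X'_0$ by inserting a chain of $e-1$ projective line bundles
along the double locus. Lemma~\ref{lem:chain} and Corollary~\ref{cor:sp}
give
\[
\wt{h}(X_0) \equiv \wt{h}(X''_0) \equiv \Psi(\wt{h}(X_{K'})).
\]
As $\Psi$ is a triangulated tensor functor, we get
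\[
\Lambda^m(\wt{h}(X_0)[d]) \equiv
\Psi\bigl(\Lambda^m(\wt{h}(X_{K'})[d])\bigr).
\]
The right hand side lies in the thick subcategory generated by
$\Psi(h(Y)) \otimes \LL$. This is contained in $\sI$, since
$\Psi(h(Y)) \in \sE$ by Corollary~\ref{cor:sp}.
\end{proof}

\begin{prop}\label{prop:SNC}
Assume $GBC_0$, and let $V$, $\sA$, $n$ and $r$ be as in
Section~\ref{section:double}. Let $D \in |\sA|$ be either smooth or the
union of two smooth divisors meeting transversally. Then
\[
\Lambda^{r+1}(\wt{h}(D)[n-1]) \equiv 0 .
\]
\end{prop}
\begin{proof}
Suppose first that $D$ is smooth, with equation $q$. Choose a section $g$
of $\sA^2$ whose zero locus is smooth and transversal to $D$. Let $W$ be
the total space of $\sA$, with tautological section $z$. We apply
Lemma~\ref{lem:pencil} with
\[
s_1 = z - q, \qquad s_2 = z + q, \qquad s_3 = g.
\]
The family is $z^2 = q^2 + tg$, which is finite over $V \times \A^1$. Its
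geometric generic fiber is a double cover as in
Proposition~\ref{prop:double}. Hence
$\Lambda^{r+1}(\wt{h}(D_1 \cup D_2)[n]) \equiv 0$. Here
$D_1 \cong D_2 \cong V$ and $D_1 \cap D_2 \cong D$. Since
$\wt{h}(V) \equiv 0$, the Mayer-Vietoris triangle gives
$\wt{h}(D_1 \cup D_2) \equiv \wt{h}(D)[-1]$. This proves the smooth case.

Suppose now that $D = D_1 \cup D_2$. We apply Lemma~\ref{lem:pencil} with
$W = V$ and a general $D_3 \in |\sA|$. The geometric generic fiber is a
smooth member of $|\sA|$ on $V_{\ov{K}}$, so the hypothesis of the lemma
holds by the smooth case.
\end{proof}

The next lemma shows that every variety is reached in this way.

\begin{lem}\label{lem:embed}
Let $X$ be smooth, connected and projective of dimension $d \ge 1$. There
is a smooth projective rational variety $V$ of dimension $d+1$ with two
smooth connected divisors $X'$ and $A$, meeting transversally, such that
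$A$ and $X' + A$ are very ample and $X'$ has a birational morphism to $X$.
\end{lem}
\begin{proof}
The variety $X$ is birational to a hypersurface in $\P^{d+1}$. An embedded
resolution of this hypersurface gives a pair $X' \subset V$. After further
blow-ups of $V$ along smooth centers in $X'$, the rational map
$X' \dashrightarrow X$ becomes a morphism. Take for $A$ a general member of
a sufficiently ample linear system.
\end{proof}

\section{K{\"u}nneth classes and their motives}\label{section:Kunneth}
In this section, we set up the category in which
Proposition~\ref{prop:SNC} will be used. Nothing here depends on a
conjecture.

\begin{defn}\label{defn:Kunneth}
Let $X$ be smooth projective. A class $\xi \in H^{*}(X)$ is a
{\sl K{\"u}nneth class} if $\xi = \Gamma_*(\pi^j_T)$ for some smooth
connected projective variety $T$, some $j$ and some
$\Gamma \in CH^*(T \times T \times X)$.
\end{defn}

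Algebraic classes are K{\"u}nneth classes, as one sees by taking $T$ to be
a point. K{\"u}nneth classes are Hodge classes.

\begin{lem}\label{lem:closure}
The K{\"u}nneth classes form a graded subspace of $H^*(X)$. They are stable
under pull-backs, push-forwards and products.
\end{lem}
\begin{proof}
They are clearly stable under algebraic correspondences and under passage
to homogeneous components. Let $\pi^i_T$ and $\pi^j_{T'}$ be nonzero. We
claim that $\pi^i_T \times \pi^j_{T'}$ is a K{\"u}nneth class. Choose
$m > 2\dim T$. Up to a permutation of the factors,
\[
\pi^{i+mj}_{T \times T'^m} = \sum_{a + b_1 + \cdots + b_m = i+mj}
\pi^a_T \times \pi^{b_1}_{T'} \times \cdots \times \pi^{b_m}_{T'} .
\]
The map $H^*((T' \times T')^m) \to H^*(T' \times T')$ which composes $m$
correspondences is itself induced by an algebraic correspondence. Applied
to the last $m$ factors, it kills a term of the sum unless all $b_k$ are
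equal to one integer $b$. In that case $a + mb = i + mj$ with
$0 \le a, i < m$, so $(a,b) = (i,j)$. This proves the claim.

Stability under exterior products follows, and hence under cup products.
Next, intersect $\pi^i_T \times \pi^j_{T'}$ with the diagonal of $T'$ and
push forward to $T \times T$. The result is $(-1)^j b_j(T')\, \pi^i_T$. So
$\pi^i_T$, and likewise $\pi^j_{T'}$, is the image of the one class
$\pi^i_T \times \pi^j_{T'}$ under an algebraic correspondence. This gives
stability under sums.
\end{proof}

Let $\sM$ be the category of pure motives over $\C$ constructed in the
usual way, with K{\"u}nneth classes as correspondences. It is an idempotent
complete rigid tensor category with $\End(\one) = \Q$, and it receives a
tensor functor from Chow motives. Cohomology defines a faithful tensor
functor $H$ from $\sM$ to graded Hodge structures. Every object is the
direct sum of objects $M_i$ of {\sl weight} $i$, which means that $H(M_i)$
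is concentrated in degree $i$. The {\sl rank} of $M$ is $\dim H(M)$.

A morphism $f : M \to M'$ is {\sl negligible} if $\tr(gf) = 0$ for all
$g : M' \to M$. These morphisms form a tensor ideal \cite[\S 7.1]{AK}. Let
$\sN$ be the quotient of $\sM$ by this ideal. It has the same objects as
$\sM$.

\begin{lem}\label{lem:semisimple}
Negligible endomorphisms are nilpotent, and $\sN$ is a semisimple abelian
category. A morphism of $\sM$ which is invertible in $\sN$ is invertible,
and direct sum decompositions lift from $\sN$ to $\sM$.
\end{lem}
\begin{proof}
This is Jannsen's argument. There are no nonzero morphisms between objects
of different weights. If $M$ has a single weight, $\End(M)$ is a subalgebra
of $\End(H(M))$ and the categorical trace is the ordinary trace up to sign.
A negligible endomorphism $f$ satisfies $\tr(f^k) = 0$ for all $k \ge 1$,
so it is nilpotent. Conversely, the elements of a nilpotent ideal are
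negligible. Thus the negligible endomorphisms of any object $M$ form the
radical of the finite-dimensional algebra $\End(M)$. Consequently,
idempotents and inverses lift, and all endomorphism algebras in $\sN$ are
semisimple. Now apply \cite[Lemma~2]{Jannsen}.
\end{proof}

Thus $\sM$ and $\sN$ have the same isomorphism classes and the same direct
summands, and an object of $\sN$ has well defined Hodge numbers. We call an
object {\sl simple} if it is simple in $\sN$. It then has a single weight.
An object is {\sl effective} if it is a summand of $h(X)$ for a smooth
projective scheme $X$. It is {\sl divisible by $\LL^c$} if it is isomorphic
to $N \otimes \LL^c$ with $N$ effective. Both properties pass to direct
sums and summands.

For an effective object $M$, we put
\[
\omega(M) = \bigoplus_i H^{i,0}(M), \qquad \nu(M) = \dim \omega(M).
\]
Then $\omega$ is a tensor functor from the effective objects of $\sM$ to
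graded complex vector spaces. It vanishes on the objects divisible by
$\LL$.

\section{Holomorphic forms, duality and coniveau}\label{section:forms}
We assume $GBC_0$ throughout this section. Our first task is to read
Proposition~\ref{prop:SNC} in the category $\sN$.

Let $X$ be smooth, connected and projective of dimension $d \ge 1$. Choose
$V$, $X'$ and $A$ as in Lemma~\ref{lem:embed}. Put $D = X' \cup A$,
$Y = X' \cap A$ and $r = r(V, \sO_V(D))$. Let $U$ and $Q$ be the kernel and
the cokernel in $\sN$ of the Mayer-Vietoris map
\[
\wt{h}(X') \oplus \wt{h}(A) \to \wt{h}(Y).
\]
They are effective. We consider the complex with zero differential
\[
R = U[d] \oplus Q[d-1].
\]
The weight pieces $U_i[d]$ and $Q_i[d-1]$ of $R$ have their cohomology in
the total degrees $i-d$ and $i-d+1$ respectively. We write
$R = R_+ \oplus R_-$, where $R_+$ collects the pieces of even total degree
and $R_-$ those of odd total degree.

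We extend $\omega$ and $\nu$ termwise to complexes with zero differential,
using the total degree. Such a complex can be regarded as a complex over
$\sM$, so $\omega$ commutes with its exterior powers. Because of the sign
rule, $\omega(\Lambda^m R_+)$ is the ordinary $m$th exterior power of the
vector space $\omega(R_+)$, while $\omega(\Lambda^m R_-)$ is the ordinary
$m$th symmetric power of $\omega(R_-)$.

\begin{lem}\label{lem:count}
With the above notation, the following hold.
\begin{enumerate}
\item All terms of $\Lambda^{r+1} R$ are divisible by $\LL$.
\item $\nu(R_-) = 0$ and $\nu(R_+) = r$.
\item $\nu(U_i) = 0$ for $i \ne d$.
\end{enumerate}
\end{lem}
\begin{proof}
Theorem~\ref{thm:weight} gives a triangulated tensor functor from $DM(\C)$
to the homotopy category $K^b(\sN)$. As $\sN$ is semisimple, every object
of $K^b(\sN)$ is isomorphic to its cohomology with zero differential. By
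the Mayer-Vietoris triangle, the image of $\wt{h}(D)[d]$ is $R$. The
complexes whose cohomology objects are divisible by $\LL$ form a thick
subcategory of $K^b(\sN)$, which therefore contains the image of $\sI$.
Thus (1) follows from Proposition~\ref{prop:SNC}.

By (1) and \eqref{eqn:sum}, we have $\omega(\Lambda^{r+1} R_-) = 0$. This
space is a symmetric power of $\omega(R_-)$, so $\nu(R_-) = 0$. Let us
write $\wt{h}^{i,0}$ for the Hodge numbers of reduced cohomology. The
definition of $U$ and $Q$ gives
\begin{equation}\label{eqn:count}
\nu(U_i) - \nu(Q_i) =
\wt{h}^{i,0}(X') + \wt{h}^{i,0}(A) - \wt{h}^{i,0}(Y).
\end{equation}
Taking the alternating sum, we get
\begin{align*}
\nu(R_+) - \nu(R_-)
&= (-1)^d \bigl(\chi(\sO_{X'}) + \chi(\sO_A) - \chi(\sO_Y) - 1\bigr) \\
&= (-1)^d \bigl(\chi(\sO_D) - \chi(\sO_V)\bigr) \\
&= (-1)^{d+1} \chi(\sO_V(-D)) = r .
\end{align*}
This proves (2).

Assertion (3) is clear for $i > d$. It holds for $i = d-1$ because
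$U_{d-1}[d]$ is a summand of $R_-$. Let $i \le d-2$. The Lefschetz
hyperplane theorem for $A \subset V$ and for $Y \subset X'$ shows that the
right hand side of \eqref{eqn:count} is zero. One of $U_i[d]$ and
$Q_i[d-1]$ is a summand of $R_-$. Hence $\nu(U_i) = \nu(Q_i) = 0$.
\end{proof}

Let $N \not\cong \one$ be a simple effective object. Choose a connected $X$
of the smallest possible dimension $d$ such that $N$ is a summand of
$h(X)$. Then $d \ge 1$, and we can make the above construction for $X$. As
$X' \to X$ is birational, $N$ is a summand of $\wt{h}(X')$. It is not a
summand of $\wt{h}(Y)$, since $\dim Y < d$. By the semisimplicity of $\sN$,
we conclude that
\begin{equation}\label{eqn:minimal}
N \ \hbox{is a summand of} \ U.
\end{equation}

\begin{prop}\label{prop:selfdual}
Let $N$ be a simple effective object of weight $w$ with $\nu(N) \ne 0$.
Then $N$ is a summand of the motive of a variety of dimension $w$, and
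$N \cong N^{\vee} \otimes \LL^{w}$.
\end{prop}
\begin{proof}
This is clear for $N \cong \one$. Otherwise we choose $X$ of minimal
dimension $d$ as above. By \eqref{eqn:minimal} and
Lemma~\ref{lem:count}(3), we have $w = d$.

Let $e \in \End_{\sM}(h(X))$ be an idempotent with image $N$. Its transpose
${}^t e$ has the image $N^{\vee} \otimes \LL^d$, which is also simple. Both
idempotents preserve $H^{d,0}(X)$. Since they are rational, they are
adjoint to each other for the positive definite Hermitian form
\[
(\alpha, \beta) \mapsto
(\sqrt{-1})^{d^2} \int_X \alpha \wedge \ov{\beta}
\]
on this space. The trace of $e \circ {}^t e \circ e$ on $H^{d,0}(X)$ equals
that of ${}^t e \circ e$. It is positive because $e$ is nonzero on
$H^{d,0}(X)$. So $e \circ {}^t e \circ e$ is not nilpotent, and it is
nonzero in $\sN$ by Lemma~\ref{lem:semisimple}. Therefore
${}^t e \circ e : N \to N^{\vee} \otimes \LL^d$ is a nonzero morphism
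between simple objects of $\sN$, and hence an isomorphism.
\end{proof}

\begin{prop}\label{prop:coniveau}
Let $N$ be an effective object such that $H^{p,q}(N) = 0$ for $q < c$. Then
there is a simple effective object $P$ with $\nu(P) \ne 0$ such that
$N \otimes P$ is divisible by $\LL^c$.
\end{prop}
\begin{proof}
It is enough to find an effective $P$ with these properties, for we can
then replace it by a simple summand on which $\nu$ is nonzero. The case
$c = 0$ is trivial.

Suppose that $c = 1$ and that $N$ is simple. Then $\nu(N) = 0$, so
$N \not\cong \one$ and \eqref{eqn:minimal} applies. We can thus write
$R = N[d] \oplus R'$, and decompose $R' = R'_+ \oplus R'_-$ as before.
Since $\nu(N) = 0$, Lemma~\ref{lem:count}(2) gives $\nu(R'_+) = r$. Let $P$
be the direct sum of the terms of $\Lambda^r R'_+$. It is effective and
$\nu(P) = 1$. By \eqref{eqn:sum}, the complex
$N[d] \otimes \Lambda^r R'_+$ is a summand of $\Lambda^{r+1} R$. Hence
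$N \otimes P$ is divisible by $\LL$, by Lemma~\ref{lem:count}(1).

If $c = 1$ and $N$ is arbitrary, we take the tensor product of the objects
$P$ attached to the simple summands of $N$. This works because $\nu$ is
multiplicative.

For $c > 1$, we first find $P_1$ with $\nu(P_1) \neq 0$ such that
$N \otimes P_1 \cong N_1 \otimes \LL$ with $N_1$ effective. As $P_1$ is
effective, we have $H^{p,q}(N_1) = 0$ for $q < c-1$. By induction, there is
$P_2$ with $\nu(P_2) \neq 0$ such that $N_1 \otimes P_2$ is divisible by
$\LL^{c-1}$. We take $P = P_1 \otimes P_2$.
\end{proof}

\section{Inverting the Lefschetz operator}\label{section:main}
We have no control over the factor $P$ in Proposition~\ref{prop:coniveau}.
In this section, we get rid of it by taking determinants, and prove our
main result.

An object $J$ of rank one has even weight $2c$ and Hodge type $(c,c)$.
Since $H$ is faithful, $J$ is invertible and the symmetry of $J \otimes J$
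is the identity. If $M$ has weight $w$ and rank $b$, we let $\det M$ be
$\Lambda^b M$ for even $w$ and $\Sym^b M$ for odd $w$. Its cohomology is
the top exterior power of the vector space $H(M)$. So it has rank one, and
\[
\det(M^{\vee}) \cong (\det M)^{-1}, \qquad
\det(M \otimes J) \cong \det M \otimes J^{b}.
\]

\begin{lem}\label{lem:torsion}
Assume $GBC_0$. Let $J$ be an effective object of rank one and weight $2c$.
Then $J^{k} \cong \LL^{ck}$ for some $k \ge 1$.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:coniveau}, there is a simple effective $P$ with
$\nu(P) \ne 0$ such that $P' = P \otimes J \otimes \LL^{-c}$ is effective.
The object $J \otimes \LL^{-c}$ is invertible of Hodge type $(0,0)$. Hence
$P'$ is simple and has the same Hodge numbers as $P$. Let $w$ and $b$ be
their common weight and rank. Proposition~\ref{prop:selfdual} applies to
both objects, and gives
\[
(\det P)^{2} \cong \LL^{wb} \cong (\det P')^{2} \cong
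(\det P)^2 \otimes (J \otimes \LL^{-c})^{2b}.
\]
We can thus take $k = 2b$.
\end{proof}

\begin{thm}\label{thm:main}
Assume $GBC_0$. Let $X$ be a smooth connected projective complex variety of
dimension $d$ with an ample class $\eta$, and let $i \le d$. Then there are
a smooth connected projective variety $T$, an integer $j$ and an algebraic
correspondence $\Gamma$ from $T \times T$ to $X \times X$ such that
$\Gamma_*(\pi^j_T) \in H^i(X) \otimes H^i(X)$ is the inverse of
\[
\eta^{d-i} : H^i(X) \to H^{2d-i}(X).
\]
\end{thm}
\begin{proof}
Put $M = h(X)_i$ and $M' = h(X)_{2d-i} \otimes \LL^{i-d}$. Multiplication
by $\eta^{d-i}$ is a morphism $u : M \to M'$ of $\sM$, and we have to show
that it is invertible. By Lemma~\ref{lem:semisimple}, it suffices to do so
in $\sN$.

Both objects have weight $i$ and the same rank $b$, which we can assume to
be positive. The object $J = \det M$ is effective of weight $ib = 2c$.
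Poincar{\'e} duality gives $M' \cong M^{\vee} \otimes \LL^i$, so that
$\det M' \cong J^{-1} \otimes \LL^{2c}$. Choose $k$ as in
Lemma~\ref{lem:torsion}. The source and the target of
$(\det u)^{\otimes k}$ are then both isomorphic to $\LL^{ck}$. This
morphism is nonzero in $\sM$ by the hard Lefschetz theorem. Since
$\End(\LL^{ck}) = \Q$, it is an isomorphism. In particular, $\det u$ is
nonzero in $\sN$.

Suppose that $u$ has a nonzero kernel in $\sN$. It then factors in $\sN$
through a summand $M''$ of $M$ of rank less than $b$. Hence $\det u$
factors through $\Lambda^b M''$ if $i$ is even, and through $\Sym^b M''$ if
$i$ is odd. This object has no cohomology and is therefore zero, a
contradiction. So $u$ is a monomorphism in $\sN$. As $M$ and $M'$ have the
same rank, it is an isomorphism.
\end{proof}

\section{Applications to the standard and Hodge conjectures}
\label{section:appl}
In this last section, we deduce consequences of Theorem~\ref{thm:main},
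first in positive characteristic and then over $\C$.

\subsection{Varieties over finite fields}
Here $B(X)$ refers to $\ell$-adic cohomology over the algebraic closure of
the ground field, for every prime $\ell$ different from the characteristic.
It does not depend on the ample class \cite[\S 2]{Kleiman}.

\begin{thm}\label{thm:finite}
Assume $GBC_0$. Let $S$ be a scheme of finite type over $\Z$ and let
$\sX \to S$ be a smooth projective morphism with geometrically connected
fibers. Then there is an integer $p_0$ such that $B(X_s)$ holds for every
closed point $s \in S$ of residue characteristic greater than $p_0$.
\end{thm}
\begin{proof}
By Noetherian induction, it suffices to treat a nonempty open subset of
$S$, and we can assume that $S$ is integral and affine. There is nothing to
prove if its function field has positive characteristic. Otherwise we embed
this field in $\C$. Let $X$ be the resulting complex variety, of dimension
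$d$, and let $\eta$ be the class of a relatively ample line bundle. For
each $i \le d$, Theorem~\ref{thm:main} gives $T$, $j$ and $\Gamma$ such
that
\begin{equation}\label{eqn:spread}
\Gamma_*(\pi^j_T) \circ \eta^{d-i} = {\rm id} \quad {\rm on} \ H^i(X).
\end{equation}
By the comparison theorem, this also holds in $\ell$-adic cohomology for
every $\ell$.

Write $\Gamma$ as a rational combination of components of Chern characters
of vector bundles. All these varieties and bundles descend to a finitely
generated subring $\sO' \subset \C$ containing $\sO(S)$, over which the
varieties $T$ are smooth and projective. Put $S' = \Spec \sO'$. By smooth
and proper base change, the $\ell$-adic cohomology groups of the fibers
form lisse sheaves on the connected scheme $S'[1/\ell]$. Chern classes and
K{\"u}nneth projectors are sections of these sheaves. So \eqref{eqn:spread}
holds at every geometric point of $S'[1/\ell]$.

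A closed point $s' \in S'$ has finite residue field. By
\cite[Theorem~2]{KM}, the $\ell$-adic K{\"u}nneth projectors of $T_{s'}$
are algebraic. Hence \eqref{eqn:spread} gives $B(X_{s'})$. Finally, the
image of $S' \to S$ contains a nonempty open subset, and every closed point
of this subset is the image of a closed point of $S'$.
\end{proof}

\begin{cor}\label{cor:finite}
Assume $GBC_0$.
\begin{enumerate}
\item Given $n$ and a polynomial $\Phi$, there is $p_0$ such that $B(X)$
holds for every smooth connected $X \subset \P^n_{\ov{\mathbb F}_p}$ with
Hilbert polynomial $\Phi$, whenever $p > p_0$.
\item A smooth projective variety over a number field satisfies the
standard conjecture of Lefschetz type modulo all but finitely many primes.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), take for $S$ the open subset of the Hilbert scheme of $\P^n_{\Z}$
with polynomial $\Phi$ over which the fibers are smooth and geometrically
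connected. For (2), we can enlarge the number field and assume that the
variety is geometrically connected. Take a smooth projective model over a
localization of the ring of integers.
\end{proof}

\subsection{Complex varieties}
Recall from \cite{Andre} that a {\sl motivated class} on $X$ is a class of
the form ${\rm pr}_{X*}(\alpha \cup *\beta)$. Here $\alpha$ and $\beta$ are
algebraic classes on some smooth projective $X \times Y$. The involution
$*$ is given by the hard Lefschetz isomorphisms of $X \times Y$ in degrees
up to the middle, and by their inverses above it.

\begin{cor}\label{cor:motivated}
Assume $GBC_0$. Then the motivated classes on smooth projective complex
varieties are exactly the K{\"u}nneth classes. In particular, each of the
following is the image of a K{\"u}nneth projector under an algebraic
correspondence.
\begin{enumerate}
\item A Hodge class on an abelian variety.
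\item Any value of a section of $R^{2p}f_*\Q$ which is algebraic at one
point, where $f$ is a smooth projective morphism to a connected variety.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorem~\ref{thm:main} and Lemma~\ref{lem:closure}, the involution $*$
is a K{\"u}nneth class, and hence so is every motivated class. Conversely,
the K{\"u}nneth projectors are motivated, and motivated classes are stable
under algebraic correspondences \cite[\S 2]{Andre}. The classes in (1) and
(2) are motivated by \cite[Th{\'e}or{\`e}mes 0.6.2, 0.5]{Andre}.
\end{proof}

Thus $GBC_0$ and the K{\"u}nneth conjecture together imply $B(X)$ for all
complex $X$, the Hodge conjecture for abelian varieties and the variational
Hodge conjecture. We end by relating the two kinds of hypotheses used in
\cite{Krishna}. Under $GBC_0$, the usual Hodge conjecture yields the
general one up to an auxiliary factor of coniveau zero.

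\begin{cor}\label{cor:GHC}
Assume $GBC_0$ and the usual Hodge conjecture. Let $X$ be smooth projective
and let $H \subset H^i(X)$ be a sub-Hodge structure with $H^{p,q} = 0$ for
$q < c$. Then there are a smooth projective variety $Y$, of some dimension
$w$, and a sub-Hodge structure $H' \subset H^w(Y)$ with $H'^{\,w,0} \ne 0$,
such that $H \otimes H'$ is supported on a closed subset of $X \times Y$ of
codimension at least $c$.
\end{cor}
\begin{proof}
By the Hodge conjecture, $\sM$ is the usual category of homological motives
and $H = H(N)$ for a summand $N$ of $h(X)$. Choose $P$ as in
Proposition~\ref{prop:coniveau} and let $w$ be its weight. By
Proposition~\ref{prop:selfdual}, $P$ is a summand of $h(Y)$ with
$\dim Y = w$. Put $H' = H(P)$. The inclusion of $N \otimes P$ in
$h(X \times Y)$ factors through some $h(Z) \otimes \LL^c$. A morphism
$h(Z) \otimes \LL^c \to h(X \times Y)$ is given by a cycle of dimension
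$\dim(X \times Y) - c$ on $Z \times X \times Y$. Its image in cohomology is
supported on the projection of this cycle to $X \times Y$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Andre} Y. Andr{\'e}, {\sl Pour une th{\'e}orie inconditionnelle
des motifs\/}, Publ. Math. IH{\'E}S, {\bf 83}, (1996), 5-49.
\bibitem{AK} Y. Andr{\'e}, B. Kahn, {\sl Nilpotence, radicaux et structures
mono{\"\i}dales\/}, with an appendix by P. O'Sullivan, Rend. Sem. Mat.
Univ. Padova, {\bf 108}, (2002), 107-291.
\bibitem{AK2} Y. Andr{\'e}, B. Kahn, {\sl Construction inconditionnelle de
groupes de Galois motiviques\/}, C. R. Math. Acad. Sci. Paris, {\bf 334},
(2002), 989-994.
\bibitem{Aoki} K. Aoki, {\sl The weight complex functor is symmetric
monoidal\/}, Adv. Math., {\bf 368}, (2020), 107145.
\bibitem{Ayoub} J. Ayoub, {\sl Les six op{\'e}rations de Grothendieck et le
formalisme des cycles {\'e}vanescents dans le monde motivique II\/},
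Ast{\'e}risque, {\bf 315}, (2007).
\bibitem{AyoubCons} J. Ayoub, {\sl The motivic vanishing cycles and the
conservation conjecture\/}, Algebraic cycles and motives, Vol. 1, London
Math. Soc. Lecture Note Ser., {\bf 343}, (2007), 3-54.
\bibitem{Beilinson} A. Beilinson, {\sl Remarks on Grothendieck's standard
conjectures\/}, Regulators, Contemp. Math., {\bf 571}, (2012), 25-32.
\bibitem{Bloch} S. Bloch, {\sl Lectures on algebraic cycles\/}, Duke Univ.
Math. Series IV, 1980.
\bibitem{BS} S. Bloch, V. Srinivas, {\sl Remarks on correspondences and
algebraic cycles\/}, Amer. J. Math., {\bf 105}, (1983), 1235-1253.
\bibitem{Bondarko} M. Bondarko, {\sl Weight structures vs. $t$-structures;
weight filtrations, spectral sequences, and complexes (for motives and in
general)\/}, J. K-Theory, {\bf 6}, (2010), 387-504.
\bibitem{Burke} A. Burke, {\sl Zero-cycles and holomorphic forms in
families\/}, arXiv:2611.34774.
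\bibitem{CD} D.-C. Cisinski, F. D{\'e}glise, {\sl Triangulated categories
of mixed motives\/}, Springer Monographs in Mathematics, 2019.
\bibitem{Jannsen} U. Jannsen, {\sl Motives, numerical equivalence, and
semi-simplicity\/}, Invent. Math., {\bf 107}, (1992), 447-452.
\bibitem{Jannsen2} U. Jannsen, {\sl Motivic sheaves and filtrations on Chow
groups\/}, Motives, Proc. Sympos. Pure Math., {\bf 55}, Part 1, (1994),
245-302.
\bibitem{KS} B. Kahn, R. Sujatha, {\sl Birational motives, II: triangulated
birational motives\/}, Int. Math. Res. Not., (2017), no. 22, 6778-6831.
\bibitem{KM} N. Katz, W. Messing, {\sl Some consequences of the Riemann
hypothesis for varieties over finite fields\/}, Invent. Math., {\bf 23},
(1974), 73-77.
\bibitem{KKMS} G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat,
{\sl Toroidal embeddings I\/}, Lecture Notes in Mathematics, {\bf 339},
Springer-Verlag, 1973.
\bibitem{Kimura} S. Kimura, {\sl Chow groups are finite dimensional, in
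some sense\/}, Math. Ann., {\bf 331}, (2005), 173-201.
\bibitem{Kleiman} S. Kleiman, {\sl Algebraic cycles and the Weil
conjectures\/}, Dix expos{\'e}s sur la cohomologie des sch{\'e}mas,
North-Holland, (1968), 359-386.
\bibitem{Krishna} A. Krishna, {\sl A cdh approach to zero-cycles on
singular varieties\/}, arXiv:1003.0264.
\bibitem{Mattuck} A. Mattuck, {\sl The field of multisymmetric
functions\/}, Proc. Amer. Math. Soc., {\bf 19}, (1968), 764-765.
\bibitem{Milne} J. Milne, {\sl Grothendieck's standard conjecture of
Lefschetz type over finite fields\/}, arXiv:2011.06563.
\bibitem{NS} J. Nicaise, E. Shinder, {\sl The motivic nearby fiber and
degeneration of stable rationality\/}, Invent. Math., {\bf 217}, (2019),
377-413.
\bibitem{OpenAI} OpenAI, {\sl Bloch's conjecture for surfaces with
$p_g = 0$\/}, preprint, September 2026, github.com/openai/math.
\bibitem{Voevodsky} V. Voevodsky, {\sl Triangulated categories of motives
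over a field\/}, Cycles, transfers, and motivic homology theories, Ann. of
Math. Stud., {\bf 143}, (2000), 188-238.
\bibitem{VoisinSelf} C. Voisin, {\sl Remarks on zero-cycles of
self-products of varieties\/}, Moduli of vector bundles, Lecture Notes in
Pure and Appl. Math., {\bf 179}, (1996), 265-285.
\bibitem{VoisinBook} C. Voisin, {\sl Hodge theory and complex algebraic
geometry II\/}, Cambridge Univ. Press, 2003.
\bibitem{VoisinCI} C. Voisin, {\sl The generalized Hodge and Bloch
conjectures are equivalent for general complete intersections\/}, Ann. Sci.
{\'E}c. Norm. Sup{\'e}r., {\bf 46}, (2013), 449-475.
\bibitem{VoisinHK} C. Voisin, {\sl On the Lefschetz standard conjecture for
Lagrangian covered hyper-K{\"a}hler varieties\/}, arXiv:2007.11872.
\end{thebibliography}
\end{document}
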